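\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{\bfseries\scshape On the equation $f\circ u=f\circ v$ for entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We find all pairs of non-constant entire functions $u,v$ such that $f\circ u=f\circ v$ for some non-constant entire function $f$. No growth condition is imposed. We prove that $(u,v)$ always lies on a line or a conic, and we list the curves that occur. This extends a 1968 theorem of Baker and Gross from polynomials $u,v$ to all entire functions, and it determines the entire functions that can be cancelled on the left.
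\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification:} 30D05, 30D35, 39B32.

\noindent{\bf Keywords:} Entire function; Functional equation; Filling disk; Algebraic dependence.

\section{Introduction and Main Results}

A basic question about composition of entire functions is how far an outer function can be cancelled, that is, what
\begin{equation}\label{eq}
f\circ u=f\circ v
\end{equation}
says about $u$ and $v$. We answer it by studying the disks in which $u$ covers a very wide annulus many times. We first fix the notation.

We write $D(a,r)=\{z:|z-a|<r\}$ and $\DD_r=D(0,r)$. The maximum modulus of $f$ is $M(r,f)$, and $T(r,f)$, $m(r,f)$, $N(r,f)$ are the Nevanlinna functions; see \cite{H}. The Chebyshev polynomial $T_n$ is defined by $T_n(\cos z)=\cos nz$. Composition of maps is often written as juxtaposition.

\begin{definition}
A holomorphic map $\sigma$ is a \emph{symmetry} of a holomorphic function $F$ if $F\circ\sigma=F$ on the domain of $\sigma$.
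\end{definition}

Baker and Gross \cite{BG} solved \eqref{eq} for polynomial inner functions.

\begin{lettertheorem}\label{A}
Let $f$ be a non-constant entire function and let $u,v$ be non-constant polynomials satisfying \eqref{eq}. Then either $v=\omega u+c$, or $u=a+h^2$ and $v=a+(h+c)^2$ with a polynomial $h$. Here $a,c,\omega$ are constants.
\end{lettertheorem}

Related equations were studied by Gross \cite{Gr} and, for polynomial inner functions, by Hansen and Shapiro \cite{HS} and Lysenko \cite{L}. When $f$ is a polynomial, the solutions are known from the work of Bilu \cite{Bi} and Pakovich \cite{Pa}. In Theorem \ref{A}, and also when $f$ is a polynomial, $(u,v)$ lies on an algebraic curve from the outset. To our knowledge the case where $f,u,v$ are all transcendental has remained open. Our main result is that it produces no other curves.

\begin{theorem}\label{t1}
If $f,u,v$ are non-constant entire functions satisfying \eqref{eq}, then $u$ and $v$ are algebraically dependent over $\C$.
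\end{theorem}

This leads to the complete solution.

\begin{theorem}\label{t2}
Let $u,v$ be non-constant entire functions. There is a non-constant entire $f$ satisfying \eqref{eq} if and only if one of the following holds, where $a,b,c$ are constants, $b\ne0$, $\omega$ is a root of unity and $h$ is entire:
\begin{enumerate}
\item[\rm(i)] $v=\omega u+c$;
\item[\rm(ii)] $u=a+h^2$, \ $v=a+(h+b)^2$;
\item[\rm(iii)] $(v-a)^2=\omega(u-a)^2+b$;
\item[\rm(iv)] $u=a+b\cos h$, \ $v=a+b\cos(h+\vartheta)$, with $\vartheta\in\pi\mathbb Q$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t3}
Let $f$ be a non-constant entire function. Then \eqref{eq} has a solution in non-constant entire functions $u\ne v$ if and only if $f=f_1\circ g$, where $g$ is one of
$$(z-a)^n,\qquad T_n(bz+a),\qquad e^{bz},\qquad \cos\bigl(b\sqrt{z-a}\bigr)\qquad(n\ge2,\ b\ne0)$$
and $f_1$ is holomorphic on $g(\C)$.
\end{theorem}

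One step of our proof resembles an idea of Zheng and Ding \cite{ZD}. They use the hyperbolic metric to turn omitted values into the covering of a wide annulus by the image of a filling disk, and then work inside that annulus. We choose disks of a similar kind for $u$ and invert $u$ over the annulus. A hyperbolic estimate then shows that $v\circ u^{-1}$ is a many-valued symmetry of $f$ close to a rotation. Its monodromy yields an approximate differential equation for $(u,v)$. We show that this forces an exact equation with algebraic coefficients, which the second main theorem can handle.

Several ideas are borrowed. Lemma \ref{koebe} is in the tradition of P\'olya \cite{Po}. Commutators of maps near the identity are used as in the work of Zassenhaus and Ghys \cite{Gh}. Lemma \ref{field} is a version of the interpolating vector fields of \cite{GV}. Lemma \ref{siegel} follows the auxiliary function and determinant methods of \cite{St,GO,BP}. The curve $Y$ below is the common right factor of \cite{ER}, and groups of germs at infinity, as in Section 3, appear in \cite{L}.

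\section{Proof of Theorem \ref{t1}}

\subsection{Some Lemmas}

By the maximum principle, for a non-constant entire $f$,
\begin{equation}\label{max}
|f(x)|=M(|x|,f)\ \text{ and }\ f(y)=f(x)\quad\Longrightarrow\quad |y|\ge|x|.
\end{equation}

\begin{lemma}\label{koebe}
Let $f$ be entire and non-constant. Let $u,v$ be holomorphic in $D(z_0,r)$, with $f\circ u=f\circ v$ and $|u|<s$. Then $|v'(z_0)|\le4(|v(z_0)|+s)/r$.
\end{lemma}

\begin{proof}
The values of $v$ lie in a component of $\{|f|<M(s,f)\}$. This component is simply connected and omits a point of modulus $s$. Apply the Schwarz lemma and Koebe's one-quarter theorem.
\end{proof}

\begin{lemma}\label{comm}
There are absolute constants $c_0,s_0>0$ with the following property. Let $F$ be entire and non-constant, and let $\alpha,\beta$ be symmetries of $F$ on $\DD_1$ with $|\alpha-\id|,|\beta-\id|\le s\le s_0$. Then $|\alpha\beta-\beta\alpha|\le e^{-c_0/s}$ on $\DD_{1/4}$.
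\end{lemma}

\begin{proof}
Put $\gamma=(\beta\alpha)^{-1}\alpha\beta$, $\delta=\gamma-\id$ and $\Lambda=c_0/s\ge1$. Then $|\delta|\le4s$ on $\DD_{0.9}$. Suppose that $|\delta|\ge e^{-\Lambda}/2$ somewhere in $\DD_{1/4}$. By the Poisson--Jensen formula, $\delta$ has $O(\Lambda)$ zeros $z_j$ in $\DD_{3/4}$, and
$$|\delta'/\delta|\le O(\Lambda)+\sum|z-z_j|^{-1}\quad\text{on }\DD_{1/2}.$$
The sum has mean $O(\Lambda)$ over $\DD_{1/4}$. Hence $|\delta'/\delta|=O(\Lambda)$ on some disk of radius comparable to $1/\Lambda$. After rescaling a smaller concentric disk to $\DD_1$, we have $|\delta'/\delta|\le1/100$, and $\alpha,\beta$ are within $\varepsilon=O(c_0)$ of the identity.

Use $P(z)=\int_0^zdt/\delta(t)$ as a coordinate. A step of $\gamma$ changes $P$ by $1+O(|\delta(0)|)$. So on $\DD_{3/4}$,
$$P\gamma^j=P+j+O(\varepsilon)\qquad\text{for }|j|=O(\varepsilon/|\delta(0)|).$$
Put $A=P\alpha-P$ and $B=P\beta-P$. Then $|A|=O(\varepsilon/|\delta(0)|)$.

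We claim that $|\im A|\le1$ on $\DD_{1/2}$. Suppose $b=|\im A(z_1)|>1$. Let $j$ be the integer nearest to $\re A(z_1)$, and put $\alpha_1=\gamma^{-j}\alpha$. Consider the rectangle
$$Q=\{|\re(P-P(z_1))|\le1,\ |\im(P-P(z_1))|\le b\}.$$
By Cauchy's estimate, $P\alpha_1-P$ has derivative $O(\varepsilon)$ with respect to $P$. So on $Q$ the maps $\alpha_1^{\pm1}$ change $P$ by $\pm(A(z_1)-j)+O(\varepsilon b)$. Let $|F|$ attain its maximum over $Q$ at $z^*$. One of the points $z^*,\alpha_1^{\pm1}(z^*)$ has $|\im(P-P(z_1))|\le b/2+O(\varepsilon b)$, and a power of $\gamma$ moves that point into the interior of $Q$. This contradicts the maximum principle.

The same bound holds for $B$. Hence $A',B'=O(1)$ on $\DD_{1/4}$, and
$$P\alpha\beta(0)-P\beta\alpha(0)=A(\beta(0))-A(0)-B(\alpha(0))+B(0)=O(\varepsilon).$$
But $\alpha\beta=\beta\alpha\gamma$ shows that the left side is $1+O(\varepsilon)$. For small $c_0$ this is impossible. So, in the original coordinate, $|\alpha\beta-\beta\alpha|\le2|\delta|\le e^{-\Lambda}$ on $\DD_{1/4}$.
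\end{proof}

For a map $\sigma$ near the identity and an integer $m$, put
$$\Delta h=h\circ\sigma-h,\qquad \mathcal L_\sigma=\sum_{j=1}^m\frac{(-1)^{j-1}}{j}\Delta^j,\qquad \xi_\sigma=\mathcal L_\sigma(\id).$$

\begin{lemma}\label{field}
Let $m$ be large. Let $\delta=\sigma-\id$ and $h$ be holomorphic in $D(w,1)$, with $|\delta|\le m^{-3}$ and $|h|\le1$. Then
$$|\mathcal L_\sigma h(w)-\xi_\sigma(w)h'(w)|\le e^{-m},\qquad|\xi_\sigma(w)-\delta(w)|\le|\delta(w)|/2.$$
\end{lemma}

\begin{proof}
Replace $\sigma$ by $\sigma_t=\id+t\delta$ with $|t|\le m$. The first $m$ iterates move points by at most $1/m$. So $\mathcal L_{\sigma_t}h(w)-\xi_{\sigma_t}(w)h'(w)$ is holomorphic in $t$ and bounded by $2^{m+2}$. It is $O(t^{m+1})$, because the formal logarithm of the automorphism $h\mapsto h\circ\sigma_t$ is a derivation. The Schwarz lemma gives the first inequality. In the same way $|\Delta^{j-1}\id|\le(2/m)^{j-1}$ on $D(w,1/2)$ for $2\le j\le m$. Hence $|\Delta^j\id(w)|\le4(2/m)^{j-1}|\delta(w)|$, which gives the second.
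\end{proof}

\begin{lemma}\label{per}
Let $g$ be holomorphic on the rectangle $a\le\re w\le b$, $|\im w|\le10$, where $b-a\ge10$. Suppose $|g(w+2\pi i)-g(w)|\le\varepsilon$ whenever both points lie in it. Then there is a holomorphic function $\hat g$ on an annulus such that $|g(w)-\hat g(e^w)|=O((b-a)\varepsilon)$ for $a+2\le\re w\le b-2$, $|\im w|\le10$.
\end{lemma}

\begin{proof}
On the slit annulus, $g(\log x)$ has a jump of size at most $\varepsilon$ across the positive axis. Subtract the Cauchy integral of this jump over $[e^{a+1},e^{b-1}]$. Deforming the path near $x$ shows that the integral is $O((b-a)\varepsilon)$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

The image of $(u,v)$ lies in an irreducible component of the analytic curve $\{f(x)=f(y)\}$. Let $Y$ be the normalization of this component. It is not compact and it receives a non-constant holomorphic map from $\C$, so $Y$ is $\C$ or $\C^*$. From now on $u,v$ denote the coordinate functions on $Y$. The map $(u,v):Y\to\C^2$ is proper and generically injective. If $Y=\C^*$, we also regard functions on $Y$ as functions on $\C$, by composing with $\exp$.

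Assume that $u$ and $v$ are algebraically independent. We reach a contradiction in six steps.

\medskip\noindent{\bf Step 1. Choice of the disks.}
Substitute $e^\zeta$ for the variable in $\C$; in this step primes denote derivatives in $\zeta$. Let $B(t)$ be the mean of $\Psi=\max(\log|u|,\log|v|,0)$ on the line $\re\zeta=t$. It is convex, non-decreasing and unbounded. For large $k$ define $t_k$ by $B(t_k)=2^k$, and put $\ell_k=t_k-t_{k-1}$. Then $\ell_{k+1}\le2\ell_k$ and $\sum\ell_k=\infty$. Taking $k+1$ at the successive records of the unbounded sequence $k^2\ell_k$, we find infinitely many $k$ with
$$\ell_{k+1}\ge\ell_k/2,\qquad\ell_k\ge k^{-2}.$$
For such $k$ put $\ell=\ell_k$ and $\zeta_s=(t_{k-1}+t_k)/2+is$. Means below are over $s\in[0,2\pi]$.

Let $S(s)$ be the maximum of $\Psi$ on $D(\zeta_s,0.9\ell)$. Since $D(\zeta_s,\ell)$ lies to the left of $\re\zeta=t_{k+1}$, subharmonicity shows that $S$ has mean $O(2^k)$. Let $I(s)$ be $\ell^{-1}$ times the area integral of $|u'/u|$ over the part of $D(\zeta_s,3\ell/4)$ where $|u|\ge\max(|v|,1)$. The disk contains a square of side $\ell$, and $B(t_k)-B(t_{k-1})=2^{k-1}$. After passing to a subsequence and possibly interchanging $u$ and $v$, the mean of $I$ is therefore at least $2^{k-2}$.

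Now put
$$\mathcal D=u\frac{d}{du},\qquad\mu=\frac vu,\qquad p=\frac{\mathcal Dv}{v},\qquad q=\frac{\mathcal Dp}{p},\qquad L=\C(u,v,p,q).$$
So $L$ is a field of meromorphic functions on $Y$. Let $n\in\{1,2,3\}$ be the largest number such that $u$ and the first $n$ of $\mu,p,q$ are algebraically independent. These $n+1$ functions form a transcendence basis of $L$, because $q$ is algebraic over $\C(u,v)$ if $p$ is.

Let $H=uv(u')^2v'$. For $d=2^{2^j}$, take the $N=d^{n+1}$ monomials in this basis with all exponents less than $d$, and multiply them by $H^{3d}$. The products are linearly independent entire functions of $e^\zeta$. Let $W_d\not\equiv0$ be their Wronskian. The mean of $\log|W_d|$ on $\re\zeta=t$ is non-decreasing in $t$. Together with Cauchy's estimates, this shows that $\log^-|W_d(\zeta_s)|$ has mean $O(Nd2^k)$ for large $k$, with a constant independent of $d$. Hence, if $j_k\to\infty$ slowly enough,
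$$T(s)=2^k+S(s)+\log^-|vu'(\zeta_s)|+\sum_{j\le j_k}\frac{\log^-|W_d(\zeta_s)|}{2^jNd}$$
has mean $O(2^k)$. So there is $s$ with $I(s)\ge cT(s)$, where $c>0$ is fixed.

We fix this $s$, write $T=T(s)$, and use $z=(\zeta-\zeta_s)/\ell$ as the variable. Then $|u|,|v|\le e^T$ on $\DD_{0.9}$, and
\begin{equation}\label{area}
\iint_{G_0}\Bigl|\frac1u\frac{du}{dz}\Bigr|\ge cT,\qquad G_0=\{z\in\DD_{3/4}:|u|\ge\max(|v|,1)\}.
\end{equation}
Also, for each fixed $d=2^{2^j}$ and large $T$,
\begin{equation}\label{wr}
|W_d(\zeta_s)|\ge\exp(-NdT\log_2d).
\end{equation}

From now on the index $k$ is suppressed, $T\to\infty$, and we pass to subsequences freely. The letters $c,C$ denote positive constants independent of $T$. A quantity is \emph{moderate} if it is at most $e^{CT}$ for some $C$. It is \emph{negligible} if it is $O(e^{-\Lambda T})$ for every $\Lambda$.

\medskip\noindent{\bf Step 2. A long strip.}
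We construct constants $\eta,\rho>0$, numbers $x_0,\omega$ with $e^{cT}\le|x_0|\le e^T$ and $|\omega|=1$, and a holomorphic map $Z:\Sigma\to\DD_{0.8}$, where
$$\Sigma=\{T^{2/3}\le\re w\le\eta T-T^{2/3},\ |\im w|\le300\}.$$
They will satisfy, at the points $Z(w)$,
\begin{equation}\label{strip}
u=x_0e^w,\qquad|\mu-\omega|,\ |p-1|,\ |q|\le e^{-3\rho T}.
\end{equation}
Moreover $Z(tT)$ will converge, locally uniformly for $0<t<\eta$, to a non-constant continuous function $Z_\infty(t)$.

Let $\Pi$ be a Taylor polynomial of $u$ of degree $O(T)$ which approximates $u$ and $du/dz$ within $e^{-3T}$ on $\DD_{0.85}$. Let $X(z)=\sum|z-z_j|^{-1}$, summed over the zeros of $\Pi$, and let $\nu$ be the measure with density $|\Pi'/\Pi|^2$. The norm of $X$ in $L^{3/2}(\DD_1)$ is $O(T)$. So for large $C_1$, \eqref{area} persists, with a smaller $c$, on $G_0\cap\{X\le C_1T\}$. By Cauchy--Schwarz this set has $\nu$-measure at least $cT^2$. The set $\{1/2\le|\Pi|\le e^{c_1T}\}$ has $\nu$-measure $O(c_1T^2)$. Hence, for small $c_1$,
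$$G=G_0\cap\{X\le C_1T,\ |\Pi|\ge e^{c_1T}\}\quad\text{satisfies}\quad\nu(G)\ge cT^2.$$

Let $R=\{|\re w|<\eta T,\ |\im w|<K\}$. Here $K\ge2000$ is a large absolute constant, and $\eta<c_1$ is small in terms of $K$. For $z\in G$, continue the solution of $\Pi(Z(w))=\Pi(z)e^w$, $Z(0)=z$, along segments in $R$. A critical point of $\Pi$ of order $j$ obstructs this only for a set of $z$ of $\nu$-measure at most $(j+1)|R|$. The total is $O(\eta KT^2)$. So $Z$ is holomorphic on $R$ for a set of $z\in G$ of measure at least $cT^2$.

For fixed $w$, the map $z\mapsto Z(w)$ is injective on that set and preserves $\nu$. By Fubini's theorem, given an absolutely continuous measure $\lambda$ of mass $O(T)$, we can choose $z$ so that the pull-back satisfies
\begin{equation}\label{mass}
Z^*\lambda(R)\le C\eta K.
\end{equation}
Put $\varepsilon=p-1$, and let $\lambda_j$ be the pull-back of spherical area by $2^j\varepsilon$. Let $\kappa\in(0,1)$ be small and $j_1=\lfloor\kappa T\rfloor$. We take for $\lambda$ the restriction to $\DD_{0.8}$ of
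$$T\cdot\text{area}+\lambda_{j_1}+\frac1{j_1}\sum_{j=0}^{j_1}\lambda_j .$$
Its mass is $O(T)$, uniformly in $\kappa$. Indeed, $\lambda_j$ is a fixed multiple of the Riesz measure of $\log(|vu'|^2+4^j|uv'-vu'|^2)$ away from common zeros, with derivatives in $\zeta$. This function is at most $CT$ on $\DD_{0.85}$ and at least $-2T$ at $0$.

The map $Z$ is univalent on unit disks. Let $t$ be real, $|t|\le\eta T-1$. While $Z(t)\in\DD_{0.77}$, Koebe's theorem bounds $|Z'(t)|^2$ by a constant times the area of $Z(D(t,1))\cap\DD_{0.8}$. So \eqref{mass} gives $\int|Z'(t)|^2dt\le C\eta K/T$ along any such interval. For small $\eta$ it follows that $Z(t)$ never leaves $\DD_{0.76}$, and that the functions $Z(tT)$ are equicontinuous. By the distortion theorem, $Z$ maps the points of $R$ at distance at least $2$ from $\partial R$ into $\DD_{0.8}$. Since
$$\log|\Pi(z_1)|-\log|\Pi(z)|\le|z_1-z|X(z),$$
a limit $Z_\infty$ satisfies $|Z_\infty(t)-Z_\infty(0)|\ge t/C_1$ for $t>0$. After changing $w$ by $O(e^{-T})$, we have $u(Z(w))=x_0e^w$ with $x_0=u(z)$.

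Regard $v,\mu,p,q$ as functions of $w$. We have $|\mu(0)|\le1$, and Lemma \ref{koebe} with $r=8$ gives $|dv/dw|\le(|v|+e^8|u|)/2$. Integrate first along the imaginary axis and then horizontally. This gives $|\mu|\le e^8+C_Ke^{-\re w/2}$ for $0\le\re w\le\eta T-20$, $|\im w|\le K-20$. Hence $|d\mu/dw|=O(1/K)$ on
$$\Sigma_0=\{\sqrt T\le\re w\le\eta T-\sqrt T,\ |\im w|\le K/2\}.$$
By \eqref{max}, every vertical segment of length $2\pi$ contains a point where $|\mu|\ge1$. So $\theta=\log\mu$ is defined on $\Sigma_0$, and $\theta'=\varepsilon=O(1/K)$. The map $\Phi(w)=w+\theta(w)$ is a symmetry of $F(w)=f(x_0e^w)$, and
\begin{equation}\label{pq}
p=\Phi',\qquad q=\Phi''/\Phi'.
\end{equation}
The image under $\Phi$ of a disk of radius $4$ contains a vertical segment of length $2\pi$. So \eqref{max} also gives a point with $|\mu|\le1$ in that disk. Thus $\re\theta$ vanishes somewhere in every disk of radius $4$ in $\Sigma_0$.

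Suppose $\varepsilon(w)\ne0$ and $D(w,60)\subset\Sigma_0$. Then $|\varepsilon-\varepsilon(w)|>|\varepsilon(w)|/2$ somewhere in $D(w,54)$. For otherwise $\re\theta$ could not vanish within distance $4$ of both points $w\pm50|\varepsilon(w)|/\varepsilon(w)$. By Montel's theorem there is therefore an absolute $c_2>0$ such that
$$1\le2^j|\varepsilon(w)|\le2\quad\Longrightarrow\quad Z^*\lambda_j(D(w,60))\ge c_2 .$$
Choose $\eta$ with $C\eta K<c_2$. By \eqref{mass}, $2^{j_1}|\varepsilon|\ne1$ on the rectangle obtained by shrinking $\Sigma_0$ by $60$ on each side. If $2^{j_1}|\varepsilon|>1$ there, then $\eta T/200$ disjoint disks each contribute at least $c_2/j_1$ to \eqref{mass}. This is impossible for small $\kappa$. So $|\varepsilon|<2^{-j_1}$ there. Integration and Cauchy's estimate give \eqref{strip}. We choose the branch of $\theta$ with $|\theta|\le4$ on $\Sigma$.

\medskip\noindent{\bf Step 3. Analytic relations on the strip.}
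Call a compact interval $J\subset(0,\eta)$ \emph{admissible} if $Z_\infty$ is non-constant on it. The interior of an admissible interval, with any finite set removed, contains an admissible interval. Put $A(J)=\{x:\log|x/x_0|\in TJ\}$. Let $h=(h_1,\dots,h_n)$ consist of the first $n$ of $\mu-\omega$, $p-1$, $q$. We use the same letters for independent variables.

\begin{lemma}\label{siegel}
Let $J$ be admissible, and let $E(x,h)$ be holomorphic and moderate on $A(J)\times\{|h_i|\le e^{-\rho T}\}$. Suppose $E(x_0e^w,h(w))$ is negligible for $w\in TJ$. Then $E$ is negligible on $A(J')\times\{|h_i|\le e^{-2\rho T}\}$ for every compact interval $J'$ in the interior of $J$.
\end{lemma}

\begin{proof}
Suppose not. Write $E=\sum e_{j\alpha}(x/x_0)^jh^\alpha$, with $j\in\mathbb Z$ and multi-indices $\alpha\ge0$. We may assume that all the limits $l_{j\alpha}=\lim T^{-1}\log|e_{j\alpha}|\in[-\infty,\infty)$ exist. On smaller regions, Cauchy's estimates bound the terms by $e^{CT-c(|j|+|\alpha|)T}$. So some $l_{j\alpha}$ is finite. Choose $r\in(\rho,2\rho)^n$ so that the finite affine functions $t\mapsto l_{j\alpha}+jt-\alpha\cdot r$ are distinct. Locally only finitely many of them affect their maximum. Hence on some admissible $J_1$ one of them, with index $(j_0,\alpha_0)$, exceeds all the others by a fixed amount.

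Give such series the submultiplicative norm
$$\Bigl\|\sum c_{j\alpha}(x/x_0)^jh^\alpha\Bigr\|=\sum|c_{j\alpha}|\max_{t\in J_1}e^{(jt-\alpha\cdot r)T}.$$
After dividing $E$ by $e_{j_0\alpha_0}(x/x_0)^{j_0}$, whose reciprocal is moderate, we have $\|E-h^{\alpha_0}\|\le\|h^{\alpha_0}\|/2$. Repeated division by $h^{\alpha_0}$ writes every series $Q$ as
$$Q=EQ_1+Q_2,\qquad\|Q_1\|\le2\|Q\|/\|h^{\alpha_0}\|,\quad\|Q_2\|\le2\|Q\|.$$
Here $Q_2$ depends linearly on $Q$ and has no term divisible by $h^{\alpha_0}$. So only $O(M^n)$ terms with $|j|+|\alpha|\le M$ can occur in $Q_2$.

Take an admissible $J_2$ in the interior of $J_1$. At the points $(x_0e^w,h(w))$ with $w\in TJ_2$, each monomial is at most $e^{-c(|j|+|\alpha|)T}$ times its norm. Fix a large $d$ as in \eqref{wr}, and put $M=d^{1+1/(2n)}$, so that $M^n=N/\sqrt d$. A combination $Q$ of the $N$ monomials of Step 1, with unit coefficient vector, has $\|Q\|\le e^{CdT}$. On a subspace of dimension at least $N/2$, all terms of $Q_2$ with $|j|+|\alpha|\le M$ vanish. For these $Q$ we obtain $|H^{3d}Q|\le e^{-cMT}$ on the curve $Z(TJ_2)$.

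The diameter of this curve is bounded below, and $|H^{3d}Q|\le e^{CdT}$ on $\DD_{0.85}$. The two-constants theorem gives $|H^{3d}Q|\le e^{-cMT}$ on $\DD_{1/2}$, with a smaller $c$. Computing the Wronskian in an orthonormal basis adapted to the subspace, we find
$$\log|W_d(\zeta_s)|\le-cNMT+CNdT$$
for large $T$, with $c,C$ independent of $d$. For large $d$ this contradicts \eqref{wr}.
\end{proof}

\noindent{\bf Step 4. An approximate differential equation.}
We show that there are an admissible $J_1$ and a holomorphic function $a=O(T)$ on $A(J_1)$ such that
\begin{equation}\label{approx}
q-a(u)+p\,a(v)\ \text{ is negligible for }w\in TJ',
\end{equation}
whenever $J'$ is compact in the interior of $J_1$.

Let $\tau(w)=w+2\pi i$ and $\sigma=\Phi^{-1}\tau^{-1}\Phi\tau$. For $\psi\in\{\tau,\Phi\}$ put $\tilde\sigma=\psi^{-1}\sigma\psi$. By \eqref{strip}, $\sigma$ and $\tilde\sigma$ are symmetries of $F$ within $O(e^{-3\rho T})$ of the identity. By Lemma \ref{comm} they commute up to $\exp(-ce^{3\rho T})$.

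Take $m=\lceil T^4\rceil$ and $\xi=\xi_\sigma$. Then $\mathcal L_\sigma\mathcal L_{\tilde\sigma}\id-\mathcal L_{\tilde\sigma}\mathcal L_\sigma\id=O(e^{-m})$, and $\mathcal L_{\tilde\sigma}\psi=\xi\circ\psi$. Lemma \ref{field} now gives $|\xi|\le1$ and
\begin{equation}\label{bracket}
\xi\tilde\xi'-\xi'\tilde\xi=O(e^{-T^4}),\qquad\text{where }\tilde\xi=(\xi\circ\psi)/\psi'.
\end{equation}
This holds at the points of $\Sigma$ at distance at least $50$ from its boundary.

Fix an admissible $J$ and a compact interval $J^+\subset(0,\eta)$ containing $J$ in its interior. Let $\chi(t)$ be the maximum of $|\xi|$ on the square $|\re w-t|,|\im w|\le10$. Suppose $\chi$ is negligible on $TJ$. Then so is $\sigma-\id$ on these squares, by Lemma \ref{field}, and hence so is $\mu\circ\tau-\mu$. By Lemma \ref{per}, $\mu-\hat\mu(u)$ is negligible for some bounded holomorphic $\hat\mu$. This contradicts Lemma \ref{siegel} with $E=h_1+\omega-\hat\mu(x)$. We may therefore assume that $\chi(t_0)\ge e^{-CT}$ for some $t_0\in TJ$.

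Let $I\subset TJ^+$ be the maximal interval containing $t_0$ on which $\chi\ge e^{-T^2}$. For $t\in I$, the minimum modulus theorem gives a circle about $t$, of radius between $30$ and $40$, on which $|\xi|\ge e^{-CT^2}$. By \eqref{bracket}, $(\xi\circ\tau)/\xi$ is constant on this circle up to $e^{-2T^3}$. So $|\xi\circ\tau-\lambda_t\xi|\le e^{-2T^3}$ inside it, for a constant $\lambda_t$. Comparing the constants for neighbouring $t$, we obtain
$$|\xi\circ\tau-\lambda_{t_0}\xi|\le e^{-T^3}\quad\text{on }D(t,30),\ t\in I.$$
At $t=t_0$ this shows that $\log|\lambda_{t_0}|=O(T)$. Write $\lambda_{t_0}=e^{2\pi ib}$ with $|\re b|\le1$ and $\im b=O(T)$. Lemma \ref{per}, applied to $e^{-bw}\xi$, gives a holomorphic function $g$ with
\begin{equation}\label{form}
\xi(w)=e^{bw}g(e^w)+O(e^{-T^3/2})
\end{equation}
on the squares with centres in $I$.

We claim that $I=TJ^+$. Let $\varphi(t)$ be the maximum of $\log|g(e^w)|$ for $|\re w-t|\le10$. It is convex, and $\varphi=\log\chi+O(T)\le CT$ on $I$. If $I$ has an endpoint in the interior of $TJ^+$, then $\varphi\le-T^2/2$ there. By convexity, $\varphi$ increases at a rate of at least $T/4$ on the other side of $t_0$. So on that side $I$ reaches the end of $TJ^+$, where $\varphi\ge cT^2$. This contradiction proves the claim.

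Thus $g$ is moderate over $J^+$, and not negligible over a smaller interval. The first paragraph of the proof of Lemma \ref{siegel}, without the variables $h$, gives an admissible interval over which
$$g(e^w)=g_je^{jw}(1+O(e^{-cT})),\qquad|g_je^{jw}|\ge e^{-CT},$$
with $j$ fixed. Over a smaller admissible $J_1$ put $a(x_0e^w)=-b-\frac{d}{dw}\log g(e^w)$. Then $a=O(T)$, and $a(x_0e^w)+\xi'/\xi$ is negligible for $|\im w|\le9$, by \eqref{form}. Now divide \eqref{bracket}, with $\psi=\Phi$, by $\xi\tilde\xi$. In view of \eqref{pq} this gives \eqref{approx}.

\medskip\noindent{\bf Step 5. An exact differential equation.}
We show that there are $\alpha,\beta\in L$ and an irreducible polynomial $\mathcal G$ such that
\begin{equation}\label{exact}
q=\alpha-p\beta,\qquad\mathcal G(u,\alpha)=\mathcal G(v,\beta)=0.
\end{equation}
We also show that the algebraic function of $x$ defined by $\mathcal G$ is finite at some place over $x=\infty$.

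The case $n=3$ is excluded by \eqref{approx} and Lemma \ref{siegel}. Write $x,y$ for $u,v$. Let $L_0=\C(x,y)$ if $n=1$, and $L_0=\C(x,y,p)$ if $n=2$. Take the norm from $L$ to $L_0$ of $q-X_1+pX_2$, with indeterminates $X_1,X_2$. Clearing denominators, we obtain a polynomial $\mathcal N(X_1,X_2)$ whose coefficients are polynomials in the generators of $L_0$. We may arrange that it is $q-X_1+pX_2$ times a polynomial in $x,y,p,q,X_1,X_2$. By \eqref{approx} and Lemma \ref{siegel}, $\mathcal N(a(x),a(y))$ is negligible on a polydisk
$$\mathcal P=\{|x/x_1-1|<1/2,\ |h_i|<e^{-2\rho T}\},\qquad y=x(\omega+h_1).$$
Here $x_1=x_0e^{tT}$, with $t$ in the interior of $J_1$.

We pass to a limiting differential field. Fix a free ultrafilter on the index set. Let $\mathcal R$ be the ring of sequences of holomorphic functions on $\mathcal P$, rescaled to the unit polydisk, that are moderate on compact sets, modulo those that are negligible on compact sets along the ultrafilter. It has the following properties.
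\begin{enumerate}
\item[(a)] $\mathcal R$ is an integral domain. Indeed, by compactness for plurisubharmonic functions, $E\ne0$ in $\mathcal R$ exactly when $T^{-1}\log|E|$ is bounded in $L^1$ on a fixed smaller polydisk, along the ultrafilter.
\item[(b)] Non-zero polynomials in the generators of $L_0$ are non-zero in $\mathcal R$.
\item[(c)] By Cauchy's estimates, the derivations $\partial_1=x\,\partial/\partial x$, $\partial_2=y\,\partial/\partial y$ and, if $n=2$, $\partial_3=\partial/\partial p$ act on $\mathcal R$.
\item[(d)] The elements $a_1=a(x)$ and $a_2=a(y)$ satisfy the same differential polynomial equations, in $x$ and in $y$ respectively. This is because negligibility on a disk spreads around the circle $|x|=|x_1|$ by the three circles theorem.
\end{enumerate}
Let $\Omega$ be the algebraic closure of the fraction field of $\mathcal R$. One of the linear factors of $\mathcal N(a_1,a_2)$ vanishes in $\Omega$. So we can embed $L$ in $\Omega$ over $L_0$ in such a way that
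\begin{equation}\label{Omega}
q=a_1-pa_2 .
\end{equation}
The derivations extend uniquely to $\Omega$ and preserve $L$.

{\bf Case A.} $n=2$, or $n=1$ and $\partial_1(\partial_2p/p)\ne0$. From \eqref{Omega} we get, respectively,
$$a_2=-\partial_3q\qquad\text{or}\qquad a_2=-\frac{\partial_1(\partial_2q/p)}{\partial_1(\partial_2p/p)}.$$
So $\alpha=a_1$ and $\beta=a_2$ lie in $L$. The derivations other than $\partial_1$ annihilate $\alpha$, so $\mathcal G(x,\alpha)=0$ for an irreducible $\mathcal G$. By (d), $\mathcal G(y,\beta)=0$. Since $a=O(T)$ and $|x|\ge e^{cT}$, the coefficient of the highest power of $x$ in $\mathcal G$ is not constant. A zero of this coefficient gives the required place.

{\bf Case B.} $n=1$ and $\partial_1(\partial_2p/p)=0$. Then $\alpha=\partial_1p/p$ is algebraic over $\C(x)$, and $\beta=-\partial_2p/p$ is algebraic over $\C(y)$. Since $\mathcal D=\partial_1+p\partial_2$ on $L$, we have $q=\alpha-p\beta$. The form $\alpha\,dx/x$ is the logarithmic differential of an algebraic function, so $\alpha$ is finite at every place over $\infty$.

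Extend the isomorphism $y\mapsto x$, $a_2\mapsto a_1$ given by (d) to algebraic closures, and denote it by a tilde. It remains to prove that $\tilde\beta=\alpha$. Put $b_1=a_1-\alpha$ and $b_2=a_2-\beta$. Then $b_1=pb_2$, and so $\partial_1b_1=\alpha b_1$ and $\partial_2b_2=\beta b_2$. Suppose $\tilde\beta\ne\alpha$. Since $b_1-\tilde b_2=\tilde\beta-\alpha$, both $b_1$ and $b_2$ are non-zero. The identity
$$\partial_1(\tilde\beta-\alpha)=(\alpha-\tilde\beta)b_1+\tilde\beta(\tilde\beta-\alpha)$$
shows that $b_1$, and hence $r=b_1/\tilde b_2$, is algebraic over $\C(x)$. From $\partial_1r/r=\tilde b_2(1-r)$ we obtain
$$b_1=\partial_1\log\frac1{1-r},\qquad\tilde b_2=\partial_1\log\frac r{1-r}.$$
Thus $b_i=\partial_ir_i/r_i$, with $r_1$ algebraic over $\C(x)$ and $r_2$ algebraic over $\C(y)$. It follows that $\mathcal D(r_1/r_2)=0$. The constants of $\mathcal D$ in the algebraic closure of $L$ are the complex numbers. So $r_1$ is a constant multiple of $r_2$, and $b_1=0$, a contradiction.

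\medskip\noindent{\bf Step 6. Conclusion.}
The pairs $(u,\alpha)$ and $(v,\beta)$ define holomorphic maps $U,V$ from $Y$ to the compact Riemann surface of $\mathcal G$. Both omit the poles of $x$. By Picard's theorem this surface is a sphere, with a coordinate $t$, and $x=R(t)$ has at most two poles. We put the place found in Step 5 at $t=\infty$. Then $U,V$ are holomorphic and algebraically independent, the map $(U,V)$ is proper, and $f_1=f\circ R$ satisfies $f_1\circ U=f_1\circ V$. Equation \eqref{exact} becomes
\begin{equation}\label{ode}
\frac{U''}{U'}+A(U)U'=\frac{V''}{V'}+A(V)V',
\end{equation}
where $A\,dt=\alpha\,dx/x+d\log(R'/R)$. The function $A$ is rational, and $A(t)=O(1/t)$ at $\infty$.

Put $\mathcal T(r)=T(r,U)+T(r,V)$. Since $U,V$ are not both rational on $Y$, a finite subset of $Y$ has counting function $o(\mathcal T)$. The estimates below hold outside a set of $r$ of finite measure.

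Let $S$ consist of the finite poles of $A$ and of $R$. Give $t\in S$ the weight $\mathrm w(t)=1-1/j$ if $R(t)\ne\infty$ and $A$ has a simple pole at $t$ with residue $1/j-1$, for an integer $j\ge2$. Otherwise put $\mathrm w(t)=1$. By properness, $U$ and $V$ both lie in $S$ at only finitely many points of $Y$.

Consider a point where $U=t\in S$ and $V\notin S$, and let $m,m'$ be the local degrees of $U,V$ there. By \eqref{ode}, $A$ has a simple pole at $t$, with residue $m'/m-1$. In all cases this implies $(m-1)+(m'-1)\ge\mathrm w(t)m$. The same holds with $U$ and $V$ interchanged. The two main theorems now give
\begin{align*}
\sum_{t\in S}\mathrm w(t)\,\mathcal T&\le\sum_{t\in S}\Bigl(m\Bigl(r,\frac1{U-t}\Bigr)+m\Bigl(r,\frac1{V-t}\Bigr)\Bigr)+N\Bigl(r,\frac1{U'V'}\Bigr)+o(\mathcal T)\\
&\le(1+o(1))\mathcal T .
\end{align*}
So $\sum\mathrm w(t)\le1$, which leaves two cases. In both we use the following fact.
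\begin{itemize}
\item[$(*)$] If a non-constant periodic entire function has the symmetry $k\mapsto\lambda k+c$, then $\lambda=\pm1$.
\end{itemize}
Indeed, $|\lambda|\ne1$ would make a level set accumulate, and a non-real $\lambda$ would give two independent periods.

{\bf Case A.} $S$ consists of two points of weight $1/2$, say $\pm1$. Then $f_1$ is entire and $A=t/(1-t^2)$. By \eqref{ode}, locally $U=\cos k$ and $V=\cos(\lambda k+c)$. By $(*)$, $\lambda=\pm1$. So $U,V$ are algebraically dependent, a contradiction.

{\bf Case B.} $S$ has at most one point, say $S\subset\{0\}$. Then $1+tA(t)=B(1/t)$ for a polynomial $B$. If $B$ is a constant $b\neq 0$, then locally
\begin{equation}\label{pow}
V^b=\lambda U^b+c.
\end{equation}
For rational $b$ this is an algebraic relation. In all other cases, the residue computation above shows that $U$ and $V$ have finitely many zeros on $Y$. Put $e_1=U'/U$, $e_2=V'/V$ and $e=e_2/e_1$. Then \eqref{ode} reads
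\begin{equation}\label{last}
e_1B(1/U)-e_2B(1/V)=e'/e .
\end{equation}

If $B=0$, then locally $U=\exp k$ and $V=\exp(\lambda k+c)$, and $(*)$ gives algebraic dependence.

Let $B=b\ne0$. If $c=0$ in \eqref{pow}, then $V/U$ is constant. Otherwise $e=\lambda U^b/V^b=1-cV^{-b}$ omits $0,1,\infty$ outside a finite set, so it is rational on $Y$. Then $dU/U$ and $dV/V$ have at most simple poles at the punctures. So $U$ and $V$ are rational, a contradiction.

Finally let $\deg B\ge1$. The meromorphic functions of characteristic $o(\mathcal T)$ form a differential field $\mathcal S$ containing $e_1$ and $e_2$. By \eqref{last}, if one of $U,V$ lay in $\mathcal S$ then both would, which is impossible. So no non-zero power of $U$ or $V$ lies in $\mathcal S$. Now functions that have logarithmic derivatives in $\mathcal S$ and are pairwise non-proportional over $\mathcal S$ are linearly independent over $\mathcal S$; to see this, differentiate a shortest relation. Hence $B(0)(e_1-e_2)=e'/e$. The rest of \eqref{last} integrates to $Q(1/U)-Q(1/V)=c$, with a non-constant polynomial $Q$. This is again an algebraic relation, and Theorem \ref{t1} is proved.

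\section{Proofs of Theorems \ref{t2} and \ref{t3}}

\subsection{Some Lemmas}

Let $\Gamma$ be the group of symmetries of $f\circ\exp$ of the form
$$\Phi(w)=w+c+\sum_{j\ge1}c_je^{-jw/N}\qquad(N\in\mathbb N)$$
that converge in some right half-plane. By \eqref{max}, applied to $\Phi$ and $\Phi^{-1}$, we have $\re c=0$. Let $\Gamma_0$ be the subgroup where $c=0$. As before, $\tau(w)=w+2\pi i$.

\begin{lemma}\label{group}
Suppose that $\Gamma_0$ is not trivial. Then it is abelian. There is $\kappa>0$ such that every $\sigma\in\Gamma_0$ has the form $w+(c(\sigma)+o(1))e^{-\kappa w}$, where $\sigma\mapsto c(\sigma)$ is an injective homomorphism into a real line through $0$. If $\Phi\in\Gamma$ has constant term $c$, then $e^{-\kappa c}=\pm1$ and $\Phi^{-1}\sigma\Phi=\sigma^{\pm1}$, with the same sign. In particular $2\kappa\in\mathbb N$.
\end{lemma}

\begin{proof}
For $\sigma_1,\sigma_2\in\Gamma_0$, Lemma \ref{comm} shows that the convergent series $\sigma_1\sigma_2-\sigma_2\sigma_1$ decays faster than any exponential. So it vanishes. Its leading term would not vanish if $\sigma_1-\id$ and $\sigma_2-\id$ had different leading exponents. This gives $\kappa$ and the injective homomorphism.

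Choose $w_j$ such that $\re w_j\to\infty$, $\im w_j\to s$, and $e^{w_j}$ is a point of maximum modulus of $f$. By \eqref{max}, $\re\sigma^{\pm1}(w_j)\ge\re w_j$. Hence $c(\sigma)e^{-i\kappa s}$ is imaginary for every $\sigma$. Finally, $c(\Phi^{-1}\sigma\Phi)=e^{-\kappa c}c(\sigma)$.
\end{proof}

\begin{lemma}\label{hyp}
Suppose that \eqref{eq} holds on $\C^*$ with
$$u=a+A\zeta+B/\zeta,\qquad v=a'+\omega_1A\zeta+\omega_2B/\zeta,$$
where $AB\omega_1\omega_2\ne0$ and $\omega_1\ne\omega_2$. Then $a=a'$, and the curve is of type {\rm(iii)} or {\rm(iv)}.
\end{lemma}

\begin{proof}
The function $f\circ u$ is invariant under the two involutions of $\C^*$ that preserve $u$ and $v$. So it is invariant under $\zeta\mapsto\lambda\zeta$, where $\lambda=\omega_2/\omega_1$, and $\lambda$ is a root of unity. Near $\zeta=\infty$, the rule $u(\zeta)\mapsto u(\lambda\zeta)$ defines a symmetry of $f$,
$$r_1(x)=a+\lambda(x-a)+(\lambda^{-1}-\lambda)AB/x+O(x^{-2}).$$
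Likewise $v$ defines $r_2$, with $a'$ and $\omega_1\omega_2AB$ in place of $a$ and $AB$. The germ $r_2^{-1}r_1$ lifts to $\Gamma_0$.

If $a\ne a'$, then $\kappa=1$, and Lemma \ref{group} gives $\{\omega_1,\omega_2\}=\{1,-1\}$. Then $r_1,r_2$ are reflections and $r_1r_2$ is a non-trivial translation. One branch of the curve at infinity lifts to $\Gamma_0$. It commutes with this translation, so it is itself a translation. This is impossible because the curve is not a line. So $a=a'$, and we may assume $a=0$.

If $\lambda=-1$, then $v^2=\omega_1^2(u^2-4AB)$ and $f(x)=f_1(x^2)$. The function $f_1$ has an affine symmetry with multiplier $\omega_1^2$, which must be a root of unity. This is (iii). If $\omega_1\omega_2=1$, rescale $\zeta$ so that $A=B$; this is (iv).

In the remaining case $\kappa=2$, so $\lambda^2=-1$, and again $f(x)=f_1(x^2)$. Then $u^2,v^2$ satisfy the hypotheses for $f_1$ in the variable $\zeta^2$. Their constant terms $2AB$ and $2\omega_1\omega_2AB$ differ, which we have just excluded.
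\end{proof}

\subsection{Proof of Theorem \ref{t2}}

In case (i), take for $f$ an exponential if $\omega=1$, and otherwise a power of $x-c/(1-\omega)$. In case (iii), compose such a function with $(x-a)^2$. In case (ii) take $\cos(2\pi b^{-1}\sqrt{x-a})$. In case (iv) take $T_n((x-a)/b)$ with $n\vartheta\in2\pi\mathbb Z$.

Conversely, assume \eqref{eq}. By Theorem \ref{t1}, $u$ and $v$ are polynomials on $Y=\C$ or Laurent polynomials on $Y=\C^*$. By \eqref{max}, at each puncture they have poles of the same order $n$. A branch of the curve there lifts to some $\Phi\in\Gamma$. By generic injectivity, $n$ is the least positive integer such that $\tau^n$ commutes with $\Phi$.

{\bf Case A.} $n=1$ at every puncture. If $Y=\C$, then $f$ has an affine symmetry, and we get (i). If $Y=\C^*$, Lemma \ref{hyp} applies.

{\bf Case B.} $n>1$ at some puncture. There $\sigma=\Phi^{-1}\tau^{-1}\Phi\tau$ is a non-trivial element of $\Gamma_0$. If $\tau$ commuted with $\sigma$, we would have $\Phi=\tau^{-n}\Phi\tau^n=\Phi\sigma^n$, which is impossible. So $\tau^{-1}\sigma\tau=\sigma^{-1}$, the integer $k=2\kappa$ is odd, and $n=2$.

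The germ $\sigma$ is the time-one map of a unique formal vector field $\xi$. Each element of $\Gamma$ preserves $\xi$ up to sign, and $\tau$ reverses it. So $1/\xi$ has a formal primitive
$$P=x^{k/2}(p_0+p_1x^{-1}+\cdots),\qquad x=e^w,\quad p_0\ne0.$$
Let $\varphi_1,\dots,\varphi_D$ be all the branches of the curve at $x=\infty$. Then $P\circ\varphi_i=\pm(P+b_i)$ with constants $b_i$. The commutator of a lift of $\varphi_i$ with $\tau$ changes $P$ by $-2b_i$, so $b_i$ is real by Lemma \ref{group}. At a puncture with $n=1$ we have $b_i=0$. At a puncture with $n=2$, the two branches have opposite non-zero values of $b_i$.

We claim that $P^2$ is a polynomial. Put $\mathcal Eh=\sum_ih\circ\varphi_i$. This operator preserves polynomials, and also series that are $O(1/x)$. We have $\mathcal E(P^2)=DP^2+\sum b_i^2$. So the part $h$ of $P^2$ with negative powers of $x$ satisfies $\mathcal Eh=Dh$. Use the formal coordinate $z=(P^2)^{1/k}$. With $\omega_i=\lim\varphi_i(x)/x$ we have $\omega_i^k=1$ and
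$$\mathcal Ez^{-j}=z^{-j}\sum_i\omega_i^{-j}\Bigl(1+\binom{-2j/k}{2}b_i^2z^{-k}+O(z^{-2k})\Bigr).$$
Suppose $h$ begins with $z^{-j}$, where $j\ge1$. Comparing coefficients of $z^{-j}$ gives $\omega_i^j=1$ for all $i$. Comparing coefficients of $z^{-j-k}$ then gives $\sum b_i^2=0$, which is false. So $\Pi=P^2$ is a polynomial of odd degree $k$.

Take $b=b_i\ne0$ and put $s=(\Pi(v)-\Pi(u)-b^2)/(2b)$. On $Y$ we have $s^2=\Pi(u)$ and $(s+b)^2=\Pi(v)$. So the curve $s^2=\Pi(x)$ has genus zero, and $\Pi$ has exactly one zero $a$ of odd order. Thus $\Pi(a+t^2)=Q(t)^2$ for an odd polynomial $Q$ of degree $k$, and
$$u=a+U^2,\qquad v=a+V^2,\qquad Q(U)=s,\qquad Q(V)=s+b.$$
Here $U,V$ are holomorphic on $Y$, with simple poles at the punctures.

If $Y=\C$, then $V$ is an affine function of $U$. It has no fixed point because $b\ne0$. So it is a non-trivial translation, and we get (ii).

If $Y=\C^*$, the involutions preserving $U$ and $V$ are distinct, by generic injectivity. So the Laurent polynomial $s(\zeta)$, whose top degree is $k$, is invariant under a non-trivial rotation. Hence $k>1$, and $s$ has no term $\zeta^{k-1}$. As $Q$ is odd, it follows that $U$ and $V$ have no constant terms. Then $s$ and $s+b$ are both odd in $\zeta$, which is impossible.

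The original functions are obtained by composing with a holomorphic map $\C\to Y$. This completes the proof.

\subsection{Proof of Theorem \ref{t3}}

Suppose $u\ne v$, and apply Theorem \ref{t2}. In case (i), $f$ has a non-trivial translation or rotation as a symmetry. In case (iii), $f$ is even about $a$. In case (ii), $f(a+t^2)$ is even and has period $b$, so it is an entire function of $\cos(2\pi t/b)$. In case (iv), $f(a+b\cos t)$ is even and has period $2\pi/n$ for some $n\ge2$, so it is an entire function of $\cos nt$. These give the four forms of $g$. Conversely, each listed $g$ satisfies $g\circ u=g\circ v$ for a pair $u\ne v$ of type (i), (ii) or (iv).

\section{Remarks}

It is essential in Theorem \ref{t1} that the same outer function appears on both sides. The functions $u=e^z$ and $v=z+e^z$ are algebraically independent, and yet $ue^u=e^v$.

Theorem \ref{t2} shows that every irreducible component of $\{f(x)=f(y)\}$, other than the listed lines and conics, has hyperbolic normalization. Such a component can still be transcendental and of genus zero. For example, $xe^x=ye^y$ is solved by the meromorphic functions $x=t/(1-e^t)$ and $y=te^t/(1-e^t)$.

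The maximum principle for $f$ is used in \eqref{max} and in Lemmas \ref{koebe} and \ref{comm}. We make no claim for meromorphic $f$.

\begin{thebibliography}{99}

\bibitem{BG} I. N. Baker and F. Gross, \emph{On factorizing entire functions}, Proc. London Math. Soc. (3) \textbf{18} (1968), 69--76.

\bibitem{Bi} Yu. F. Bilu, \emph{Quadratic factors of $f(x)-g(y)$}, Acta Arith. \textbf{90} (1999), 341--355.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{ER} A. Eremenko and L. A. Rubel, \emph{The arithmetic of entire functions under composition}, Adv. Math. \textbf{124} (1996), 334--354.

\bibitem{GV} V. Gelfreich and A. Vieiro, \emph{Interpolating vector fields for near identity maps and averaging}, Nonlinearity \textbf{31} (2018), 4263--4289.

\bibitem{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. \textbf{24} (1993), 137--178.

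\bibitem{Gr} F. Gross, \emph{Entire solutions of the functional equation $\alpha(\beta(z))=\alpha(\gamma(z))+c$}, J. Indian Math. Soc. \textbf{32} (1968).

\bibitem{GO} F. Gross and C. F. Osgood, \emph{A simple proof of a theorem of Steinmetz}, J. Math. Anal. Appl. \textbf{143} (1989), 290--294.

\bibitem{HS} L. J. Hansen and H. S. Shapiro, \emph{Graphs and functional equations}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{18} (1993), 125--146.

\bibitem{H} W. K. Hayman, \emph{Meromorphic Functions}, Clarendon Press, Oxford, 1964.

\bibitem{L} S. A. Lysenko, \emph{On the functional equation $f(p(z))=g(q(z))$, where $p$ and $q$ are ``generalized'' polynomials and $f$ and $g$ are meromorphic functions}, Izv. Math. \textbf{60} (1996), 963--984.

\bibitem{Pa} F. Pakovich, \emph{On the equation $P(f)=Q(g)$, where $P,Q$ are polynomials and $f,g$ are entire functions}, Amer. J. Math. \textbf{132} (2010), 1591--1607.

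\bibitem{Po} G. P\'olya, \emph{On an integral function of an integral function}, J. London Math. Soc. \textbf{1} (1926), 12--15.

\bibitem{St} N. Steinmetz, \emph{\"Uber die faktorisierbaren L\"osungen gew\"ohnlicher Differentialgleichungen}, Math. Z. \textbf{170} (1980), 169--180.

\bibitem{ZD} J. H. Zheng and J. Ding, \emph{On the iterations and the argument distribution of meromorphic functions}, arXiv preprint, December 2019.

\end{thebibliography}
\end{document}
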